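\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theorem*}{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Sg}{\mathcal{S}}
\newcommand{\eg}{\epsilon_\Gamma}
\DeclareMathOperator{\mre}{Re}
\DeclareMathOperator{\sgn}{sgn}
\allowdisplaybreaks

\title[The plasmonic spectrum of the cube]{The plasmonic spectrum of the cube and of other domains with a cubic corner}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the spectral type of the plasmonic problem for the cube when $-3<\epsilon<-1/3$, the range of permittivities for which its edges are resonant. In the corresponding interval $(-1/4,1/4)$, the Neumann--Poincar\'e operator has no eigenvalues, and its spectrum is purely absolutely continuous of infinite multiplicity. The same holds for all rectangular boxes, for all axis-parallel polyhedra whose convex hull is not a cube, and for every convex body which has a cubic corner and lacks the mirror symmetries of that corner. The proof rests on a local rigidity theorem at the vertex of an octant.
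\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain with connected exterior, representing a particle of permittivity $\epsilon<0$ in vacuum. A static plasmon is a non-zero potential $U$ of finite energy which vanishes at infinity, is harmonic off $\partial\Omega$, and satisfies
\begin{equation}\label{eq:trans}
U_{\rm int}=U_{\rm ext},\qquad \epsilon\,\partial_nU_{\rm int}=\partial_nU_{\rm ext}\qquad\text{on }\partial\Omega.
\end{equation}
Write $U=\Sg\rho$, where $\Sg$ is the single layer potential, and let
$$K^*\rho(x)=\frac1{4\pi}\,\mathrm{p.v.}\!\int_{\partial\Omega}\frac{(x-y)\cdot n_x}{|x-y|^3}\rho(y)\,dS(y)$$
be the adjoint Neumann--Poincar\'e operator. Then \eqref{eq:trans} becomes
\begin{equation}\label{eq:lambda}
K^*\rho=\lambda\rho,\qquad \lambda=\frac{\epsilon+1}{2(\epsilon-1)}.
\end{equation}
The operator $K^*$ is self-adjoint on the energy space $\EE(\partial\Omega)$, which is $H^{-1/2}(\partial\Omega)$ with the norm $\langle\Sg\rho,\rho\rangle^{1/2}$, see \cite{HP13,KPS07}. It is compact if $\partial\Omega$ is smooth, and plasmons then give a basis.

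De Le\'on-Contreras and Perfekt \cite{dLCP} characterized the essential spectrum of $K^*$ for Lipschitz polyhedra. An edge of angle $\pi/2$ contributes the interval $[-1/4,1/4]$, that is, $-3\le\epsilon\le-1/3$, and the vertices may enlarge it. For the cube, the computations of Helsing and Perfekt \cite{HP13} point to the interval $[-1/4,\mu_+]$ with $\mu_+\approx0.34726$. Localization of this kind has recently been extended to general blow-up limits \cite{Jung}.

These results locate the essential spectrum but say nothing about its nature. In particular, they do not decide whether a sharp cube has plasmons inside its essential spectrum. Plasmon modes of the cube have been computed in physics since the work of Fuchs \cite{Fuchs}, whereas the numerics of \cite{HP13} suggest that its polarizability has a continuous spectral density. In \cite{HP13}, a possible singular part of the spectral measure had to be set aside.

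More is known in other geometries. The spectrum is purely absolutely continuous for two intersecting discs \cite{KLY17} and for the infinite wedge \cite{Per19}, where variables separate. For a planar domain with a corner, Perfekt \cite{Per21} proved that there is no singular continuous spectrum and that the embedded eigenvalues are discrete. Embedded eigenvalues do occur, both in the plane \cite{LS19} and for a surface of revolution with a conical point \cite{LPS22}. In both constructions they are protected by a symmetry. We know of no earlier result that excludes embedded eigenvalues for a bounded polyhedron.

\subsection{Results}
A point of $\partial\Omega$ is a \emph{cubic corner} if, in suitable orthonormal coordinates centered there, $\Omega$ agrees near the origin with the octant $\hat\Gamma=(0,\infty)^3$. The three reflections which interchange two of these coordinates are the \emph{mirrors} of the corner, and the line $x_1=x_2=x_3$ is its \emph{axis}. The corner is \emph{protruding} if $\Omega\subset\{x_1+x_2+x_3>0\}$. Every cubic corner of a convex domain is protruding. A polyhedron is \emph{axis-parallel} if its faces are parallel to three fixed, mutually orthogonal planes.

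\begin{theorem*}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain with connected exterior, and suppose that one of the following holds:
\begin{enumerate}[\rm (a)]
\item $\Omega$ is a cube;
\item $\Omega$ is an axis-parallel polyhedron whose convex hull is not a cube;
\item $\Omega$ is convex, has a cubic corner, and is not invariant under all three mirrors of that corner;
\item $\Omega$ has two protruding cubic corners whose axes do not meet.
\end{enumerate}
Then the part of $K^*\colon\EE(\partial\Omega)\to\EE(\partial\Omega)$ in $(-1/4,1/4)$ is unitarily equivalent to multiplication by $\lambda$ on $L^2((-1/4,1/4),d\lambda;\ell^2)$. In particular, $\Omega$ has no plasmon with $-3<\epsilon<-1/3$.
\end{theorem*}

Cases (a) and (b) together cover all rectangular boxes. In (c) and (d) no regularity beyond Lipschitz is assumed away from the cubic corners. Thus a single corner can determine the spectral type for the whole domain.

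In a uniform applied field $E\in\R^3$, one seeks a solution of \eqref{eq:trans} of the form $U=E\cdot x+\Sg\rho$. The polarizability is represented by the spectral measure $\nu_E$ of the charge $E\cdot n$, cf. \cite{HP13}. The next result applies to every axis-parallel Lipschitz polyhedron with connected exterior.

\begin{theorem*}
Suppose that $\Omega$ has two protruding cubic corners with non-parallel axes, and let $E\ne0$. Then there is no $\epsilon\in(-3,-1/3)$ for which \eqref{eq:trans} has a solution $E\cdot x+\Sg\rho$ with $\rho\in\EE(\partial\Omega)$. The measure $\nu_E$ is absolutely continuous on $(-1/4,1/4)$, and its support contains this interval.
\end{theorem*}

Both theorems come from a local statement, Theorem~\ref{thm:local}. Let $U$ solve \eqref{eq:trans} with finite energy near a cubic corner, where $0<|\lambda|<1/4$, and let $\sigma$ be a mirror. Then, outside the octant,
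$$U+\sgn(\lambda)\,U\circ\sigma$$
is invariant under the half-turns about the three edges. For a potential decaying away from a protruding corner, this function must then vanish. So the only way in which a plasmon can avoid radiating into the edges is by mirror symmetry.

The proof begins with the fact that finite energy forces $U$ to be unusually regular along a resonant edge. We then apply the operators $L_3L_1^aL_2^b$, where the $L_j$ generate rotations and $a,b$ are odd. These preserve the transmission conditions, and Green's formula turns them into identities between the leading coefficients at the three edges. The identities leave only one possible order of vanishing.

Our results do not cover the thresholds $\pm1/4$, the interval $(1/4,\mu_+]$ generated by the vertices of the cube, or the symmetric domains left out of (b) and (c).

Several ingredients have precedents. Higher order operators that preserve boundary conditions underlie the embedding formulae of diffraction theory \cite{CS05,SCSV10}. The passage from homogeneous to general solutions follows Agmon and Nirenberg \cite{AN63}. The treatment of the singular spectrum is in the spirit of subordinacy theory \cite{GP87,KL00}, and the final step for the cube is a reflection argument of the kind used for $T$-coercivity \cite{BCC12}. The conclusion is reminiscent of the theorem that rectangular corners always scatter \cite{BPS14}, although the equation and the mechanism are different.

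\subsection{Organization}
Section~\ref{sec:prelim} fixes notation and reduces the transmission conditions at a right angle to a quasi-periodicity condition. Section~\ref{sec:sphere} studies the problem on the spherical triangle cut out by the octant, and Section~\ref{sec:octant} proves the local theorem. Section~\ref{sec:energy} contains the spectral theory and the proofs of the two theorems above.

\section{Notation and Preliminaries}\label{sec:prelim}
\subsection{The energy space}
Let $\dot H^1\subset L^6(\R^3)$ be the homogeneous Sobolev space with scalar product $\langle u,\psi\rangle=\int\nabla u\cdot\nabla\bar\psi\,dx$. Define a self-adjoint operator $T$ on $\dot H^1$ by
$$\langle Tu,\psi\rangle=\int_{\R^3}\big(\tfrac12-\chi_\Omega\big)\nabla u\cdot\nabla\bar\psi\,dx.$$
Equivalently,
\begin{equation}\label{eq:T}
\int_\Omega\nabla(T+\tfrac12)u\cdot\nabla\psi\,dx+\int_{\R^3\setminus\Omega}\nabla(T-\tfrac12)u\cdot\nabla\psi\,dx=0,\qquad\psi\in\dot H^1.
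\end{equation}
The functions with zero trace on $\partial\Omega$ form an invariant subspace on which $T^2=1/4$. Its orthogonal complement $\HH$ consists of the functions that are harmonic off $\partial\Omega$. The map $\Sg\colon\EE(\partial\Omega)\to\HH$ is unitary and $\Sg K^*=T\Sg$, see \cite{HP13,KPS07}. We therefore work with $T$ on $\HH$. An element of $\HH$ which vanishes near infinity is zero, since the exterior is connected.

\subsection{The octant}
Let $\Gamma=\partial\hat\Gamma$, $\hat\gamma=\hat\Gamma\cap S^2$ and $\gamma=\Gamma\cap S^2$. The spherical triangle $\hat\gamma$ has corners $e_1,e_2,e_3$. We write $r_j$ for the reflection $x_j\mapsto-x_j$, and $g_j=-r_j$ for the half-turn about the $x_j$-axis. The unit ball is denoted by $B$. When a cubic corner of $\Omega$ is under discussion, we scale so that $\Omega\cap2B=\hat\Gamma\cap2B$.

The parameters $\epsilon$ and $\lambda$ are always related by \eqref{eq:lambda}. Unless otherwise stated, $0<|\lambda|<1/4$; that is, $-3<\epsilon<-1/3$ and $\epsilon\ne-1$. Let $\eg$ equal $\epsilon$ in $\hat\Gamma$ and $1$ elsewhere, and put
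$$\varsigma=\sgn\lambda,\quad\alpha=\frac{3\epsilon+1}2,\quad\beta=\frac{\epsilon+3}2,\quad\eta=\sqrt{-\beta/\alpha},\quad\kappa=\frac{1-\eta}{1+\eta}.$$
Then $\eta>0$, $0<|\kappa|<1$ and $\kappa+1/\kappa=1/(2\lambda)$. Hence there is a $\tau>0$ such that
\begin{equation}\label{eq:tau}
\kappa=\varsigma e^{-\pi\tau/2},\qquad\lambda=\frac{\varsigma}{4\cosh(\pi\tau/2)}.
\end{equation}

On $S^2$ we write $\Delta$ for the Laplace--Beltrami operator and $\|\cdot\|$ for the $L^2$-norm. For $f,g\in L^2(S^2)$, we say that $f\in\DD_{\max}$ and $Af=g$ if, for $\psi\in C^\infty(S^2)$,
\begin{equation}\label{eq:veryweak}
\begin{aligned}
-\int\eg f\Delta\psi&=\int\eg g\psi&&\text{whenever }\partial_n\psi=0\text{ on }\gamma,\\
-\int f\Delta\psi&=\int g\psi&&\text{whenever }\psi=0\text{ on }\gamma.
\end{aligned}
\end{equation}
This is a very weak form of the equation $-\Delta f=g$ with the transmission conditions \eqref{eq:trans}. The operator $A$ is closed. Let $\DD=\DD_{\max}\cap H^1(S^2)$.

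\begin{definition}
A function $\Psi\in L^2(B)$ is a \emph{generalized solution} if, for $\psi\in C_c^\infty(B\setminus\{0\})$, we have $\int\eg\Psi\Delta\psi\,dx=0$ whenever $\partial_n\psi=0$ on $\Gamma$, and $\int\Psi\Delta\psi\,dx=0$ whenever $\psi=0$ on $\Gamma$. It is \emph{regular} if
$$\Psi[k](\omega)=\int_0^1k(r)\Psi(r\omega)\,dr$$
belongs to $H^1(S^2)$ for every $k\in C_c^\infty(0,1)$.
\end{definition}
Testing with $k(r)\psi(\omega)$ shows that every generalized solution satisfies
\begin{equation}\label{eq:Ak}
\Psi[k]\in\DD_{\max},\qquad A\Psi[k]=\Psi[(r^2k')'].
\end{equation}
Weak solutions in $H^1(B)$ of $\operatorname{div}(\eg\nabla\Psi)=0$ are regular generalized solutions.

Let $W$ be harmonic in $B\setminus\overline{\hat\Gamma}$. We call $W$ \emph{half-turn symmetric} if $W(g_jx)=W(x)$ whenever both $x$ and $g_jx$ lie in this set, for $j=1,2,3$. The set of such $x$ is connected, so by analytic continuation it is enough that
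\begin{equation}\label{eq:halfturn}
W\circ r_1=W\circ r_2=W\circ r_3\qquad\text{in }\hat\Gamma\cap B.
\end{equation}

\subsection{Unfolding a corner}\label{subsec:unfold}
We describe the construction at $e_3$. At the other corners we permute the coordinates. On the hemisphere $\omega_3>0$ we use the stereographic coordinate
$$w=\frac{\omega_1+i\omega_2}{1+\omega_3}=\varrho e^{i\phi},\qquad\varrho=e^{-s},$$
so that $\hat\gamma$ is given by $0<\varrho<1$, $0<\phi<\pi/2$. For a function $f$ on $S^2$, define on $\hat\gamma$
$$f_0=f,\qquad f_1=f\circ r_1,\qquad f_2=f\circ r_1r_2,\qquad f_3=f\circ r_2,$$
and
\begin{align*}
N&=\epsilon f_0+f_1+f_2+f_3,&D&=f_0-f_1+f_2-f_3,\\
S&=2\epsilon f_0-(\epsilon+1)f_2+\tfrac{1-\epsilon}2(f_1+f_3),&Q&=\alpha(f_1-f_3).
\end{align*}
Direct computation gives
\begin{gather}
\epsilon f_0^2+f_1^2+f_2^2+f_3^2=\frac{N^2}{\epsilon+3}+\frac{\epsilon D^2}{3\epsilon+1}+\frac{S^2-\eta^2Q^2}{2\alpha\beta},\label{eq:quad}\\
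f_0=\frac N{\epsilon+3}+\frac D{3\epsilon+1}+\frac S{\alpha\beta}.\label{eq:f0}
\end{gather}
In particular, the change of unknowns is invertible. Extend $N$ to the hemisphere so that it is even under $r_1$ and $r_2$, and extend $D$ so that it is odd under both. Define $v=v(f)$ on the universal cover of the punctured hemisphere by
\begin{equation}\label{eq:v}
v(\phi)=S(\phi)+\eta Q(\phi),\qquad v(-\phi)=\kappa\big(S(\phi)-\eta Q(\phi)\big),\qquad0<\phi<\pi/2,
\end{equation}
and by $v(\phi+\pi)=\kappa^{-2}v(\phi)=e^{\pi\tau}v(\phi)$. Then $v$ has an expansion
$$v=\sum_{n\in\mathbb Z}v_n(\varrho)e^{(\tau+2in)\phi},$$
and $\sum|v_n|^2$ is comparable to $\int_{-\pi/2}^{\pi/2}|v|^2\,d\phi$. We put $\mu_0=i\tau$ and $\mu_n=2|n|-i\tau\sgn n$ for $n\ne0$, so that $\mu_n^2=-(\tau+2in)^2$.

\begin{lemma}\label{lem:unfold}
If $Af=g$, then $-\Delta N(f)=N(g)$ and $-\Delta D(f)=D(g)$ in the open hemisphere, and $-\Delta v(f)=v(g)$ on the cover of the punctured hemisphere. If $\sigma$ is the mirror that fixes $e_3$, then
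\begin{equation}\label{eq:mirror}
v_n(f\circ\sigma)=\varsigma(-1)^nv_n(f).
\end{equation}
\end{lemma}
\begin{proof}
For $N$ and $D$, use test functions in \eqref{eq:veryweak} that are even, respectively odd, under both $r_1$ and $r_2$. In the same way, the equation holds across $\phi=0$ for the odd extensions of $f_0-f_3$ and $f_1-f_2$, and for the even extensions of $\epsilon f_0+f_3$ and $f_1+f_2$. We have
\begin{equation}\label{eq:SQ}
\begin{aligned}
S+Q&=2\epsilon(f_0-f_3)+(\epsilon+1)(f_1-f_2),\\
S+\eta^2Q&=2(\epsilon f_0+f_3)-(\epsilon+1)(f_1+f_2),
\end{aligned}
\end{equation}
and for $|\phi|<\pi/2$,
\begin{equation}\label{eq:evenodd}
(1+\eta)v=(S+\eta^2Q)^{\rm even}+\eta(S+Q)^{\rm odd}.
\end{equation}
So $v$ satisfies the equation across $\phi=0$. Across $\phi=\pi/2$ the roles of $f_1$ and $f_3$ are exchanged. With extensions now taken about that line,
$$(1-\eta)v=(S-\eta^2Q)^{\rm even}-\eta(S-Q)^{\rm odd},$$
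and the equation holds there as well. Finally, $\sigma$ replaces $S(\phi)$ and $Q(\phi)$ by $S(\pi/2-\phi)$ and $-Q(\pi/2-\phi)$. Hence it replaces $v(\phi)$ by $\kappa^{-1}v(\phi-\pi/2)$, and \eqref{eq:tau} gives \eqref{eq:mirror}.
\end{proof}
The conditions on $N,D,S,Q$ at $\phi=0$ and $\phi=\pi/2$ used in this proof are equivalent to the transmission conditions on these two sides, together with $C^1$-matching across their continuations. By elliptic regularity, every $f\in\DD_{\max}$ is piecewise $H^2$ away from the corners, with local norms bounded by $C(\|f\|+\|Af\|)$, and satisfies \eqref{eq:trans} on the open sides. Since points have zero capacity, it follows that
\begin{equation}\label{eq:sym}
\int\eg(Af)h=\int\eg\nabla f\cdot\nabla h=\int\eg f\,Ah,\qquad f,h\in\DD.
\end{equation}

\section{Analysis on the spherical triangle}\label{sec:sphere}
\subsection{Corner asymptotics and a resolvent estimate}
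\begin{lemma}\label{lem:asymp}
Let $f\in\DD_{\max}$. At each corner, on the half-strip $\Sigma=\{s>1,\ |\phi|<\pi/2\}$,
$$v=(c_+e^{i\tau s}+c_-e^{-i\tau s})e^{\tau\phi}+\tilde v,\qquad|c_\pm|+\|\tilde v\|_{H^1(\Sigma)}\le C(\|f\|+\|Af\|).$$
We have $f\in\DD$ if and only if $c_\pm=0$ at all three corners. Moreover, $\DD$ is closed in the graph norm of $A$ and is continuously contained in $H^1(S^2)$.
\end{lemma}
\begin{proof}
We have $\Delta=\cosh^2s\,(\partial_s^2+\partial_\phi^2)$, and the area element is $ds\,d\phi/\cosh^2s$. Multiply $v$ by a cut-off function of $s$ that vanishes for $s\le1/2$ and equals $1$ for $s\ge1$. The modes of the product satisfy
$$-\partial_s^2v_n+\mu_n^2v_n=h_n,\qquad\sum_n\int\big(|e^{-s}v_n|^2+|e^sh_n|^2\big)\,ds\le C(\|f\|+\|Af\|)^2.$$
For $n\ne0$ we have $\mre\mu_n\ge2$, so the growth condition forces $v_n=(2\mu_n)^{-1}e^{-\mu_n|\cdot|}*h_n$. By Young's inequality, the $L^2(ds)$-norms of $nv_n$ and $\partial_sv_n$ are bounded by a constant times that of $h_n$. For $n=0$,
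$$v_0=c_+e^{i\tau s}+c_-e^{-i\tau s}+\frac1\tau\int_s^\infty\sin(\tau(s-s'))h_0(s')\,ds',$$
where the integral and its derivative are $O(e^{-s})$. This proves the expansion. The remaining claims follow because $N$ and $D$ are $H^2$ near the corner and the Dirichlet integral is conformally invariant.
\end{proof}

\begin{lemma}\label{lem:resolvent}
For each $\theta\in(0,2\pi)$ there is a constant $C$ such that
$$|\zeta|\,\|f\|\le C\|(A-\zeta)f\|,\qquad f\in\DD,\quad\arg\zeta=\theta,\quad|\zeta|\ge C.$$
\end{lemma}
\begin{proof}
We first prove the corresponding estimate for the flat Laplacian in the variable $w$, when $v$ has bounded support in $\varrho$ and finite Dirichlet integral. By scaling we may take $|\zeta|=1$. Each mode then satisfies
$$-v_n''-\varrho^{-1}v_n'+\mu_n^2\varrho^{-2}v_n-\zeta v_n=h_n,$$
and we need $\|v_n\|\le C\|h_n\|$ in $L^2(\varrho\,d\varrho)$, uniformly in $n$. Multiplying by $\bar v_n$ gives
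$$\|v_n'\|^2+\mu_n^2\|v_n/\varrho\|^2-\zeta\|v_n\|^2=(h_n,v_n).$$
For large $|n|$ the numbers $1$, $\mu_n^2$ and $-\zeta$ lie in a fixed sector of opening less than $\pi$, and the estimate follows.

For each of the remaining $n$, let $z=\sqrt{-\zeta}$ with $\mre z>0$, and let $G$ be the operator on $L^2(\varrho\,d\varrho)$ with kernel
$$G(\varrho,\varrho')=I_{\mu_n}(z\min(\varrho,\varrho'))\,K_{\mu_n}(z\max(\varrho,\varrho')).$$
Since $\mre\mu_n\ge0$ and $\mu_n\neq0$, the standard bounds for Bessel functions give $\sqrt{\varrho\varrho'}\,|G(\varrho,\varrho')|\le Ce^{-|\varrho-\varrho'|\mre z}$. So $G$ is bounded, and $v_n-Gh_n=cK_{\mu_n}(z\varrho)$ for some $c$. If $n\ne0$, then $c=0$ because $K_{\mu_n}(z\varrho)$ is not square integrable at $0$. If $n=0$, then $v_0\to0$ and $Gh_0=c'\varrho^{i\tau}+o(1)$ as $\varrho\to0$. The expansion of $K_{i\tau}(z\varrho)$ contains $\varrho^{-i\tau}$, so again $c=0$. This proves the flat estimate.

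Now $\Delta$ is $\frac14(1+\varrho^2)^2$ times the flat Laplacian. If $v$ is supported in $\varrho<\delta$, freezing this factor costs $O(\delta^2)|\zeta|\|v\|$, which can be absorbed for small $\delta$. The other local unknowns are $N$ and $D$ at a corner, the even and odd combinations at a side, and $f$ itself away from $\gamma$. They satisfy equations without an interface. After cutting them off, the estimate holds for them because $-\Delta\ge0$ on $S^2$.

Choose the cut-off functions radial and locally constant at the corners. The commutators are then bounded by the $H^1$-norm of $f$ on a compact set that avoids the corners. By the local $H^2$-estimate and interpolation, this norm is at most $\delta'\|Af\|+C_{\delta'}\|f\|$ for any $\delta'>0$. Summing, we get
$$|\zeta|\|f\|\le C\|(A-\zeta)f\|+C(\delta'|\zeta|+C_{\delta'})\|f\|.$$
It remains to take $\delta'$ small and $|\zeta|$ large.
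\end{proof}

\subsection{Eigenfunctions of finite energy}
Throughout this subsection, $f\in\DD$ and $Af=\zeta f$, where $\zeta=\ell(\ell+1)$ is any complex number. At each corner, $v_n$ solves Legendre's equation of order $\mu_n$. Finite energy forces $v_0=0$, and for $n\ne0$,
$$v_n=c_n\varrho^{\mu_n}\,{}_2F_1\Big(-\ell,\ell+1;1+\mu_n;\frac{\varrho^2}{1+\varrho^2}\Big).$$
The hypergeometric factor tends to $1$ as $|n|\to\infty$, uniformly for complex $|\varrho|\le1/2$. Summing separately over $n>0$ and $n<0$, we find that
\begin{equation}\label{eq:towers}
v=w^{-i\tau}F_++\bar w^{i\tau}F_-,
\end{equation}
where $F_\pm$ are real analytic near $w=0$. In particular, $f$ is continuous on $S^2$.

At the corner $e_j$, let $p_j$ be the least $n>0$ with $c_n\ne0$, and let $q_j$ be the least $n>0$ with $c_{-n}\ne0$. We use the value $\infty$ if there is no such $n$. When these indices are finite, the lowest order terms of $F_+$ and $F_-$ are non-zero multiples of $w^{2p_j}$ and $\bar w^{2q_j}$. By \eqref{eq:mirror}, the indices do not depend on the side of $\gamma$ from which the angle is measured. We call $f$ \emph{trivial} if all six indices are infinite.

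\begin{lemma}\label{lem:trivial}
Suppose that $f\ne0$ is trivial. Then $f\circ r_1=f\circ r_2=f\circ r_3$ on $\hat\gamma$, we have $\zeta\ge0$, and there is no $h\in\DD$ with $(A-\zeta)h=f$.
\end{lemma}
\begin{proof}
The first claim says that $Q=0$ at each corner. Since also $S=0$, on the hemisphere $\omega_j>0$ we have $f=X_j+Y_j/\eg$, where $X_j$ and $Y_j$ are constant multiples of $N$ and $D$. Thus the restriction of $f$ to the exterior of $\hat\gamma$ continues analytically to each of these hemispheres. The continuations agree on overlaps, and they define an eigenfunction of $-\Delta$ on $S^2$ which is invariant under every $g_j$. Hence $\zeta\ge0$ and $f=X+Y/\eg$, where $X$ and $Y$ are spherical harmonics, $X$ is even under every $r_j$, and $Y$ is odd under every $r_j$.

Both $\bar X$ and $\bar Y/\eg$ lie in $\DD$ and in the kernel of $A-\zeta$. If $f=(A-\zeta)h$, then \eqref{eq:sym} gives
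$$0=\int\eg f\bar X=\frac{\epsilon+7}8\|X\|^2,\qquad0=\int f\bar Y=\frac{1/\epsilon+7}8\|Y\|^2.$$
Both factors are non-zero, so $f=0$, a contradiction.
\end{proof}

The next lemma is an application of Darboux's method: a singularity at one corner shows up in the large order coefficients at the others.

\begin{lemma}\label{lem:darboux}
If $f$ is not trivial, then all six indices are finite.
\end{lemma}
\begin{proof}
By symmetry it is enough to show that $p_3$ and $q_3$ are finite if $p_1$ or $q_1$ is. Let $v$ be the unfolding at $e_3$. We study its values on the equator $\varrho=1$ near $\phi=0$, which is the point $e_1$.

Let $(\varrho',\vartheta)$ be stereographic polar coordinates at $e_1$, with $\vartheta=0$ on the side leading to $e_3$ and $\vartheta=\pi/2$ on the side leading to $e_2$. Consider a non-zero summand of \eqref{eq:towers} at $e_1$. Its lowest order term is a multiple of $\varrho'^\mu e^{\pm i\mu\vartheta}$, with $\mu\notin\R$. By \eqref{eq:f0}, \eqref{eq:v} and the identity $(1-\kappa)/(1+\kappa)=\eta$, this term contributes to $f_0$ a non-zero multiple of
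$$\varrho'^\mu(\cos\mu\vartheta\mp i\eta\sin\mu\vartheta).$$
By the transmission conditions at $\vartheta=0$, the matching term of $f_3=f\circ r_2$ is $\varrho'^\mu(\cos\mu\vartheta\pm i\epsilon\eta\sin\mu\vartheta)$. The functions $f_1=f\circ r_1$ and $f_2=f\circ r_1r_2$ are smooth near $e_1$. By \eqref{eq:SQ} and \eqref{eq:evenodd}, the corresponding term of $v$, for $|\vartheta|\le\pi/2$, is therefore a non-zero multiple of
$$2\varrho'^\mu(\cos\mu\vartheta\mp i\epsilon\eta^2\sin\mu\vartheta)=(1\mp\epsilon\eta^2)\varrho'^\mu e^{i\mu\vartheta}+(1\pm\epsilon\eta^2)\varrho'^\mu e^{-i\mu\vartheta}.$$
Neither coefficient vanishes. Indeed, $\epsilon\eta^2<0$, and $\epsilon\eta^2=-1$ would mean that $\epsilon^2=1$.

On each side of $\phi=0$, the function $v(1,\phi)$ is a sum of $1$, $|\phi|^{i\tau}$ and $|\phi|^{-i\tau}$ multiplied by functions that are smooth up to $\phi=0$. We have just seen that its terms of degree $\mu$ add up to
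$$a_1(0+i\phi)^\mu+a_2(0-i\phi)^\mu,\qquad a_1a_2\ne0.$$
The Fourier transforms of $(0\pm i\phi)^\mu$ are non-zero multiples of $|\xi|^{-\mu-1}$, supported on opposite half-lines. Let $\chi$ be a smooth cut-off function equal to $1$ near $0$. The Fourier transform of $\chi v(1,\cdot)$ has asymptotic expansions in powers of $|\xi|$ as $\xi\to+\infty$ and as $\xi\to-\infty$, and both contain $|\xi|^{-\mu-1}$ with a non-zero coefficient.

If $p_3$ or $q_3$ were infinite, then $e^{-\tau\phi}v(1,\phi)$ would be a continuous periodic function with a one-sided Fourier series. The transform of $\chi v(1,\cdot)$ would then decrease rapidly in one direction, a contradiction.
\end{proof}

We come to the key step of the paper.

\begin{theorem}\label{thm:rigid}
If $f$ is not trivial, then $p_j=q_j=1$ for $j=1,2,3$. Consequently, $f$ is trivial if $f\circ\sigma=\varsigma f$ for some mirror $\sigma$.
\end{theorem}
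\begin{proof}
Let $L_j$ be the vector field that generates rotations about the $x_j$-axis. For odd $a,b\ge1$, put
$$\Lambda=L_3L_1^aL_2^b.$$
The reflection $r_j$ commutes with $L_j$ and anticommutes with the other two fields. So $\Lambda$ commutes with $\Delta$ and with every $r_j$. Apply $\Lambda$ to $f$ on each side of $\gamma$, away from the corners. The result $h=\Lambda f$ has the unfoldings $\Lambda N$, $\Lambda D$ and $\Lambda v$. In particular, $h$ satisfies $-\Delta h=\zeta h$ and the transmission conditions, although it may be singular at the corners.

Apply Green's formula to $f$ and $h$, with weight $\eg$, on the complement of three small discs about the corners. The contribution of one circle is
$$\int_0^{2\pi}\eg\,(f\partial_\varrho h-h\partial_\varrho f)\varrho\,d\phi.$$
We compute it by polarizing \eqref{eq:quad}, noting that $S^2-\eta^2Q^2=\kappa^{-1}v(\phi)v(-\phi)$. The terms in $N$ and $D$ tend to zero with $\varrho$. What remains is $\pi/(4\alpha\beta\kappa)$ times
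$$\mathcal B_j=\sum_n\varrho\big(v_n(f)v_n(h)'-v_n(h)v_n(f)'\big).$$
Each summand is the Wronskian of two solutions of the same Legendre equation, and so it is independent of $\varrho$. We conclude that
\begin{equation}\label{eq:residue}
\mathcal B_1+\mathcal B_2+\mathcal B_3=0.
\end{equation}

At $e_j$, the field $L_j$ is a multiple of $\partial_\phi$ and preserves degrees of homogeneity. Each of the other two fields lowers the degree by at most one. Thus $\Lambda$ lowers the degree at $e_j$ by at most $2d_j$, where
$$2d_1=1+b,\qquad2d_2=1+a,\qquad2d_3=a+b.$$
By Lemma~\ref{lem:darboux}, the numbers $m_j=p_j+q_j\ge2$ are finite. Insert \eqref{eq:towers} in $\mathcal B_j$. Products of two terms from the same summand of \eqref{eq:towers} carry a factor $\varrho^{\pm2i\tau}$ and do not contribute to the constant term. The mixed products are $O(\varrho^{2m_j-2d_j})$. Hence
\begin{equation}\label{eq:zero}
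\mathcal B_j=0\qquad\text{if }d_j<m_j.
\end{equation}

Suppose next that $d_3=m_3=:m$. Then only the leading terms $cw^\mu$ and $c'\bar w^{\mu'}$ of $v$ contribute to $\mathcal B_3$. Here $cc'\ne0$, and
$$\mu=2p_3-i\tau,\qquad\mu'=2q_3+i\tau,\qquad\mu+\mu'=2m.$$
With $w=w_1+iw_2$, the part of $\Lambda$ that lowers the degree by $2m$ is a non-zero constant times $\Lambda_0=\partial_\phi\partial_{w_2}^a\partial_{w_1}^b$. Write $[\mu]=\mu(\mu-1)\cdots(\mu-2m)$. Since $a$ is odd,
$$\Lambda_0w^\mu=i^{a+1}[\mu]\,w^{-\mu'},\qquad\Lambda_0\bar w^{\mu'}=i^{a+1}[\mu']\,\bar w^{-\mu}.$$
The product $[\mu]$ has an odd number of factors, so $[\mu']=-[\mu]$. The functions $w^\mu$ and $\bar w^{-\mu}$ belong to the mode $n=p_3$, while $\bar w^{\mu'}$ and $w^{-\mu'}$ belong to the mode $n=-q_3$. Thus $\mathcal B_3$ is a non-zero constant times
$$cc'\big(-2\mu[\mu']-2\mu'[\mu]\big)=2cc'(\mu-\mu')[\mu].$$
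Since $\tau>0$, this proves that
\begin{equation}\label{eq:nonzero}
\mathcal B_3\ne0\qquad\text{if }d_3=m_3.
\end{equation}

Number the corners so that $m_3$ is the smallest of the $m_j$, and choose $a=3$ and $b=2m_3-3$. Then $d_3=m_3$, $d_1=m_3-1<m_1$ and $d_2=2$. By \eqref{eq:residue}, \eqref{eq:zero} and \eqref{eq:nonzero}, we must have $m_2\le2$. Hence $m_2=m_3=2$. Exchanging the roles of $e_1$ and $e_2$ gives $m_1=2$ as well. So all six indices equal $1$.

Finally, if $f\circ\sigma=\varsigma f$, then \eqref{eq:mirror} shows that all odd modes vanish at the corner fixed by $\sigma$. This is incompatible with $p_j=1$.
\end{proof}

\section{Analysis on the octant}\label{sec:octant}
We now pass from homogeneous solutions to arbitrary ones. In particular, we must rule out solutions that vanish to infinite order at the vertex. We will use the following fact \cite[Section~XI.9]{DS}. If $R$ belongs to the Schatten class $\mathfrak S_3$, then $d(z)=\det_3(I-zR)$ and $d(z)(I-zR)^{-1}$ are entire functions bounded by $Ce^{C|z|^3}$, and $d(0)=1$.

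\begin{theorem}\label{thm:local}
Let $0<|\lambda|<1/4$, let $\Psi$ be a regular generalized solution, and let $\sigma$ be a mirror. Then $\Psi+\varsigma\,\Psi\circ\sigma$ is half-turn symmetric. If $\lambda=0$, then every weak solution $\Psi\in H^1(B)$ is itself half-turn symmetric.
\end{theorem}
\begin{proof}
If $\lambda=0$, then $\epsilon=-1$. The function $\Psi-\Psi\circ r_j$, which is harmonic in $\hat\Gamma\cap B$, then has zero Cauchy data on the face $x_j=0$. It therefore vanishes, and \eqref{eq:halfturn} holds.

Suppose that $\lambda\ne0$, and let $W=\Psi+\varsigma\Psi\circ\sigma$. This is a regular generalized solution with $W\circ\sigma=\varsigma W$. Let $\Phi(t)$, $t\ge1$, be the convolution in $t$ of $e^{-t/2}W(e^{-t}\,\cdot\,)$ with a mollifier of small support. By \eqref{eq:Ak}, $\Phi$ is a smooth function with values in $\DD$, and
$$\Phi''=(A+\tfrac14)\Phi.$$
Since $W\in L^2(B)$, the function $\Phi$ and its derivatives are $O(e^t)$ in the graph norm. Choose a smooth $\chi$ with $\chi=0$ for $t\le1$ and $\chi=1$ for $t\ge2$, and let
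$$F(z)=\int_1^\infty e^{-zt}\chi(t)\Phi(t)\,dt,\qquad\mre z>1.$$
Then
\begin{equation}\label{eq:F}
(A+\tfrac14-z^2)F(z)=G(z),\qquad F(z)\circ\sigma=\varsigma F(z),
\end{equation}
where $G$ is entire with values in $L^2(S^2)$ and $\|G(z)\|\le Ce^{2|z|}$.

By Lemmas~\ref{lem:asymp} and \ref{lem:resolvent}, there is a $\zeta_0<0$ for which $A-\zeta_0\colon\DD\to L^2(S^2)$ has a bounded left inverse $R$. It maps $L^2(S^2)$ into $H^1(S^2)$. So, as an operator on $L^2(S^2)$, it has singular values $O(n^{-1/2})$ and belongs to $\mathfrak S_3$. From \eqref{eq:F} we obtain
$$F(z)=R\big(I-(z^2-\tfrac14-\zeta_0)R\big)^{-1}G(z).$$
Thus $F$ continues meromorphically to $\C$ with values in $\DD$. It is a quotient of entire functions of finite order, and \eqref{eq:F} persists by analytic continuation.

Let $z_0$ be a pole, let $f$ be the leading Laurent coefficient there, and put $\zeta=z_0^2-1/4$. Then $Af=\zeta f$ and $f\circ\sigma=\varsigma f$, so $f$ is trivial by Theorem~\ref{thm:rigid}. By Lemma~\ref{lem:trivial}, $z_0\ne0$. If the pole were multiple, the next Laurent coefficient $h$ would satisfy $(A-\zeta)h=2z_0f$, which the same lemma excludes. So all poles are simple and have trivial residues.

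Fix $i\ne j$ and $\psi\in L^2(\hat\gamma)$, and define $P(f)=\int_{\hat\gamma}(f\circ r_i-f\circ r_j)\psi$. This functional annihilates trivial eigenfunctions. Hence $P(F(z))$ is entire, and it has finite order since it is a quotient of entire functions of finite order. By Lemma~\ref{lem:resolvent} and \eqref{eq:F}, it is $O(e^{2|z|})$ along every non-real ray from the origin. The Phragm\'en--Lindel\"of principle, applied in finitely many narrow sectors, gives $|P(F(z))|\le Ce^{3|z|}$ throughout $\C$. By the Paley--Wiener theorem, $P(\Phi(t))=0$ for $t>3$.

Since $\psi$ and the mollifier were arbitrary, $W\circ r_i=W\circ r_j$ in $\hat\Gamma\cap e^{-3}B$. Both sides are harmonic in $\hat\Gamma\cap B$, so \eqref{eq:halfturn} follows.
\end{proof}

\section{Spectral theory on the energy space}\label{sec:energy}
In this section $\Omega$ has a cubic corner. For $\varsigma=\pm1$, let $\HH_\varsigma\subset\HH$ be the subspace of vectors whose spectral measure is singular with respect to Lebesgue measure and concentrated on $\{\lambda:0<\varsigma\lambda<1/4\}$. It includes the corresponding eigenvectors, and it is invariant under $T$ and under complex conjugation.

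\subsection{The singular subspace near a cubic corner}
\begin{lemma}\label{lem:HS}
The map $\HH\ni u\mapsto Tu|_B\in L^2(B)$ is Hilbert--Schmidt.
\end{lemma}
\begin{proof}
Let $d(x)$ be the distance from $x$ to the coordinate axes. Since $1/d\in L^1(B)$, it suffices to prove that
$$|Tu(x)|\le Cd(x)^{-1/2}\|u\|_{\dot H^1},\qquad x\in B.$$
If $x$ is at distance at least $d(x)/4$ from $\Gamma$, this follows from the mean value property and the embedding in $L^6$. Otherwise, suppose that $x$ is close to the face $x_1=0$. For $u\in\HH$, the odd function $u-u\circ r_1$ is harmonic across this face, and the same applies to $Tu$. By \eqref{eq:T}, the even extension from $x_1>0$ of
$$(T+\tfrac12)u+((T-\tfrac12)u)\circ r_1=Tu+Tu\circ r_1+\tfrac12(u-u\circ r_1)$$
is also harmonic across the face. On either side, $Tu$ is a linear combination of these three harmonic functions. The mean value property on a ball of radius $d(x)/4$ completes the proof.
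\end{proof}

\begin{proposition}\label{prop:singular}
If $f\in\HH_\varsigma$ and $\sigma$ is a mirror of a cubic corner, then $f+\varsigma f\circ\sigma$ is half-turn symmetric at that corner.
\end{proposition}
\begin{proof}
By density we may assume that the spectral measure $\nu$ of $f$ is supported in a compact interval contained in $\{0<\varsigma\lambda<1/4\}$. By Lemma~\ref{lem:HS}, the map $h\mapsto h(T)f|_B$ from $L^2(\nu)$ to $L^2(B)$ is Hilbert--Schmidt. It therefore has a kernel,
\begin{equation}\label{eq:expansion}
h(T)f|_B=\int h(\lambda)\Psi_\lambda\,d\nu(\lambda),\qquad\int\|\Psi_\lambda\|_{L^2(B)}^2\,d\nu<\infty.
\end{equation}
Insert $u=h(T)f$ in \eqref{eq:T}, and in the identity $\langle u,\psi\rangle=0$ for $\psi$ vanishing on $\partial\Omega$. The classes of test functions in the definition of a generalized solution are separable and do not depend on $\lambda$. It follows that $\Psi_\lambda$ is a generalized solution with parameter $\lambda$, for $\nu$-almost every $\lambda$.

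We claim that $\Psi_\lambda$ is regular for $\nu$-almost every $\lambda$. Fix $k\in C_c^\infty(0,1)$ and a corner of $\gamma$, say $e_3$. For $u\in L^2(B)$ put
$$y_u(s)=\int_0^{\pi/4}\big(u[k]\circ r_1-u[k]\circ r_2\big)(s,\phi)\,d\phi,\qquad s>1.$$
Poincar\'e's inequality on the circles $s=\text{const}$ gives $\|y_u\|_{L^2(1,\infty)}\le C\|u\|_{\dot H^1}$ for $u\in\HH$. Together with \eqref{eq:expansion} and duality in $L^2(\nu)$, this yields
\begin{equation}\label{eq:bessel}
\int\Big|\int_1^{1+L}y_{\Psi_\lambda}(s)e^{-i\xi s}\,ds\Big|^2d\nu(\lambda)\le CL,\qquad\xi\in\R,\quad L\ge1.
\end{equation}
On the other hand, Lemma~\ref{lem:asymp} and \eqref{eq:v} show that, with $\tau=\tau(\lambda)$,
$$y_{\Psi_\lambda}(s)=a_+(\lambda)e^{i\tau s}+a_-(\lambda)e^{-i\tau s}+\tilde y_\lambda(s),\qquad\tilde y_\lambda\in L^2(1,\infty).$$
Here $a_\pm$ is a non-zero multiple of the coefficient $c_\pm$ of $\Psi_\lambda[k]$, because $e^{\tau\phi}-\kappa^{-1}e^{-\tau\phi}$ has no zero in $(0,\pi/4)$. The functions $a_\pm$ are measurable, being limits of averages.

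Let $X_M$ be the set where $|a_+|+|a_-|+\|\tilde y_\lambda\|_{L^2}\le M$, and let $\tau_0>0$. If $\lambda\in X_M$ and $|\tau-\tau_0|\le1/L$, then the inner integral in \eqref{eq:bessel}, with $\xi=\pm\tau_0$, has modulus at least $L|a_\pm|/2-CM\sqrt L$. Therefore
$$\int_{X_M\cap\{|\tau-\tau_0|\le1/L\}}|a_\pm|^2\,d\nu\le\frac{C_M}L.$$
The map $\lambda\mapsto\tau$ is a diffeomorphism, so $|a_\pm|^2\,d\nu$ is absolutely continuous on $X_M$. Since $\nu$ is singular and $M$ is arbitrary, $a_\pm=0$ $\nu$-almost everywhere.

Apply this at all three corners and to a countable dense set of functions $k$. By Lemma~\ref{lem:asymp} and \eqref{eq:Ak}, the claim follows. Theorem~\ref{thm:local} now applies to $\nu$-almost every $\Psi_\lambda$, and we conclude by taking $h=1$ in \eqref{eq:expansion}.
\end{proof}

\subsection{The absolutely continuous subspace}
The following is an application of Cook's method \cite{RS3}, with the wedge as the model, cf. \cite{Per19}.

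\begin{proposition}\label{prop:ac}
The absolutely continuous part of $T$ has infinite multiplicity almost everywhere on $(-1/4,1/4)$.
\end{proposition}
\begin{proof}
Fix $\varsigma$, and let $\lambda=\lambda(\tau)$ be given by \eqref{eq:tau}. In this proof $(e^{-s},\phi,x_3)$ are cylindrical coordinates. Let $Y_\tau(\phi)$ be the function on the circle whose unfoldings are $N=D=0$ and $v=e^{\tau\phi}$. It depends smoothly on $\tau$, and $e^{\pm i\tau s}Y_\tau(\phi)$ solves the transmission problem for a quadrant away from its vertex. Choose a smooth $\chi$ with $\chi(s)=0$ for $s\le1$ and $\chi(s)=1$ for $s\ge2$. For $h\in C_c^\infty((0,\infty)\times(0,1/2))$, let
$$U_t=\chi(s)\int_0^\infty h(\tau,x_3)e^{-i(\varsigma\tau s+t\lambda(\tau))}Y_\tau(\phi)\,d\tau.$$
The phase is stationary only where $s=t|\lambda'(\tau)|$. As $t\to+\infty$, the integral and its derivatives are therefore $O(t^{-\infty})$ for $0\le s\le ct$, for some $c>0$. They are bounded everywhere.

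We test $(T-i\partial_t)U_t$ against functions $\psi\in C_c^\infty(\R^3)$ that vanish near the $x_3$-axis. These are dense in $\dot H^1$. Since $\frac12-\chi_\Omega-\lambda=(\frac12-\lambda)\eg$ in $B$, the derivatives in $x_1$ and $x_2$ leave only terms supported where $\chi'\ne0$. The derivatives in $x_3$ are integrated against the volume element $e^{-2s}\,ds\,d\phi\,dx_3$. Both contributions are $O(t^{-\infty})\|\psi\|_{\dot H^1}$. Hence the limit $Jh=\lim_{t\to\infty}e^{itT}U_t$ exists in $\dot H^1$, and $e^{-itT}Jh=J(e^{-it\lambda}h)$. By Plancherel's theorem in $s$,
$$\|Jh\|_{\dot H^1}^2=2\pi\iint|h(\tau,x_3)|^2\Big(\int_0^{2\pi}\tau^2|Y_\tau|^2+|Y_\tau'|^2\,d\phi\Big)\,d\tau\,dx_3.$$
So the closure of the range of $J$ reduces $T$, and there $T$ is unitarily equivalent to multiplication by $\lambda$ on $L^2(\{0<\varsigma\lambda<1/4\};L^2(0,1/2))$. This subspace lies in $\HH$, because $T^2=1/4$ on $\HH^\perp$.
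\end{proof}

\subsection{From the corner to infinity}
Let $H=\{x_1+x_2+x_3<0\}$. This half-space is invariant under the mirrors, and it lies outside $\overline\Omega$ if the corner is protruding.

\begin{lemma}\label{lem:halfspace}
Let $W$ be harmonic in $H$ and equal there to an affine function plus an element of $L^6(H)$. If $W(g_jx)=W(x)$ for $x\in H\cap g_jH\cap B$ and $j=1,2,3$, then $W$ is constant.
\end{lemma}
\begin{proof}
The identities extend to the convex sets $H\cap g_jH$. The four half-spaces $H,g_1H,g_2H,g_3H$ cover $\R^3\setminus\{0\}$, because their normals span $\R^3$ and sum to zero. So $W$ extends to a harmonic function on $\R^3\setminus\{0\}$ which is invariant under every $g_j$. The extension lies in $L^6$ near $0$, so the singularity is removable. By the mean value property it grows at most linearly. It is therefore affine, and by invariance it is constant.
\end{proof}

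\begin{theorem}\label{thm:far}
Suppose that $\Omega$ has a protruding cubic corner. Then $0$ is not an eigenvalue of $T$. If $f\in\HH_\varsigma$ and $\sigma$ is a mirror of the corner, then $f\circ\sigma=-\varsigma f$ in $H$ and near infinity. If $\HH_\varsigma\ne\{0\}$, then the axes of all protruding cubic corners pass through a common point.
\end{theorem}
\begin{proof}
The first two claims follow from Lemma~\ref{lem:halfspace}, together with Theorem~\ref{thm:local} and Proposition~\ref{prop:singular} respectively.

Let $0\ne f\in\HH_\varsigma$, and expand $f=f^{(0)}+f^{(1)}+\cdots$ at infinity in homogeneous terms of consecutive degrees, with $f^{(0)}\ne0$. Since $f^{(0)}$ decays, the map $a\mapsto a\cdot\nabla f^{(0)}$ is injective on $\R^3$. Consider the group of isometries $x\mapsto Rx+a$ that preserve $f$ near infinity up to sign. Each of them satisfies
$$a\cdot\nabla f^{(0)}=\pm f^{(1)}\circ R^{-1}-f^{(1)}.$$
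Hence the vectors $a$ are bounded, and the group has a fixed point. This point lies on every mirror of every protruding cubic corner, and so on every axis.
\end{proof}

We can now prove the two theorems stated in the introduction.

\begin{theorem}\label{thm:main}
In each of the cases {\rm(a)--(d)} of the introduction, the part of $K^*$ in $(-1/4,1/4)$ is unitarily equivalent to multiplication by $\lambda$ on $L^2((-1/4,1/4);\ell^2)$.
\end{theorem}
\begin{proof}
In each case there is a protruding cubic corner; for (b) see below. By Proposition~\ref{prop:ac}, Theorem~\ref{thm:far} and the multiplicity theory of self-adjoint operators, it is enough to show that $\HH_\varsigma=\{0\}$ for $\varsigma=\pm1$. Case (d) is contained in Theorem~\ref{thm:far}.

\smallskip
\emph{Case} (a). Let $\Omega=(-1,1)^3$ and $0\ne f\in\HH_\varsigma$. Each of the six reflections $\sigma$ in the planes $x_i=\pm x_j$ is a mirror of a corner and a symmetry of $\Omega$. The function $f+\varsigma f\circ\sigma\in\HH$ vanishes near infinity, so it is zero. The six planes cut $\Omega$ into pyramids $\Pi$, one over each face, with apex $0$. Let $\Pi'$ be the reflection of $\Pi$ in its base. The pyramids $\Pi'$ are disjoint and lie outside $\Omega$. Write $I_{\rm int}$ and $I_{\rm ext}$ for the interior and exterior Dirichlet integrals of $f$, so that $2\langle Tf,f\rangle=I_{\rm ext}-I_{\rm int}$.

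If $\varsigma=1$, then $f$ vanishes on the lateral faces of each $\Pi$. Reflect $f|_\Pi$ to $\Pi'$, and extend by zero to the rest of the exterior. This gives an exterior function with the same trace as $f$ and with energy $I_{\rm int}$. By Dirichlet's principle, $I_{\rm ext}\le I_{\rm int}$.

If $\varsigma=-1$, reflect $f|_{\Pi'}$ to $\Pi$. The pieces match on the lateral faces, because $f$ is even under the six reflections. This gives an interior function with the same trace as $f$, and so $I_{\rm int}\le I_{\rm ext}$.

In both cases $\varsigma\langle Tf,f\rangle\le0$, which contradicts the definition of $\HH_\varsigma$.

\smallskip
\emph{Case} (b). Let $z$ be a vertex of the convex hull. Near $z$ the polyhedron is a union of octants, and it lies in an open half-space whose normal can be chosen to have no zero component. Such a half-space contains exactly one octant. So $z$ is a cubic corner, and the three backward extensions of its edges avoid $\overline\Omega$. For each $\delta\in\{\pm1\}^3$, a vertex that maximizes $\delta\cdot x$ is protruding.

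Suppose that $0\ne f\in\HH_\varsigma$. The mirrors of the protruding corners include planes of all six diagonal directions, and by Theorem~\ref{thm:far} they pass through one point, which we take as the origin. Then $f\circ\sigma=-\varsigma f$ near infinity for all six reflections in the planes $x_i=\pm x_j$. Each $g_j$ is a product of two of these. So $f$ near infinity, and in particular its leading term $f^{(0)}$, is invariant under every $g_j$.

Let $z$ be any vertex of the hull and let $\sigma$ be one of its mirrors. By Proposition~\ref{prop:singular}, $W=f+\varsigma f\circ\sigma$ is half-turn symmetric at $z$. Continuing analytically along the backward extensions of the edges, we see that $W$ is invariant near infinity under the three half-turns at $z$. Now $\sigma$ differs by a translation from the parallel reflection through the origin. Thus $W=f-f(\cdot+a)$ near infinity, for a vector $a$ which vanishes precisely when $\sigma$ fixes the origin. If $a\ne0$, the leading term of $W$ is $-a\cdot\nabla f^{(0)}$, and it must be invariant under every $g_j$. This forces $g_ja=a$ for all $j$, which is impossible. Hence the axis of every vertex of the hull passes through the origin.

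Two vertices of the hull with the same orientation cannot share an axis. So there is exactly one vertex of each orientation, and it has the form $t_\delta\delta$ with $\delta\in\{\pm1\}^3$. Each face of the bounding box of $\Omega$ contains vertices of the hull of all four orientations adjacent to that face. Hence all the $t_\delta$ are equal and the hull is a cube, contrary to assumption.

\smallskip
\emph{Case} (c). Choose a mirror $\sigma$ with $\Omega'=\sigma\Omega\ne\Omega$. For $f\in\HH_\varsigma$ write $W_f=f+\varsigma f\circ\sigma$. By Theorem~\ref{thm:far}, $W_f$ vanishes on the exterior of $\Omega\cup\Omega'$, which is connected. It then follows from \eqref{eq:T} that $W_{(T+1/2)f}$ has zero interior normal derivative on $\Gamma\cap B$. Its trace there is also zero, so it vanishes in the convex set $\Omega\cap\Omega'$. Since $T+1/2$ is invertible on $\HH_\varsigma$, every $W_f$ vanishes in $\Omega\cap\Omega'$.

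Take polar coordinates about a point of $\Omega$ on the axis. Along almost every ray, $W_f$ is absolutely continuous and vanishes except between the two boundaries. Thus it has zero trace on both $\partial\Omega$ and $\partial\Omega'$. It is therefore orthogonal to $f$ and to $f\circ\sigma$, and so $W_f=0$. The same is true of $W_{Tf}$. Comparing the definition of $Tf$ with its image under $\sigma$ now gives
\begin{equation}\label{eq:two}
\int(\chi_\Omega-\chi_{\Omega'})\nabla f\cdot\nabla\psi\,dx=0,\qquad\psi\in\dot H^1.
\end{equation}

We may assume that $f$ is real. Let $f_M$ be its truncation at the levels $\pm M$. Let $p$ and $p'$ be the gauge functions of $\Omega$ and $\Omega'$, and put $h=p'-p$ on $S^2$. The open set $V=\Omega\setminus\overline{\Omega'}$ is non-empty, since $\Omega$ and $\Omega'$ have the same volume. It lies over $\{h>0\}$ and has radial thickness at most $Ch$. By convexity, $\Delta h$ is a finite measure on $S^2$. Hence
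$$\int_{0<h<\delta}|\nabla h|^2=\int_{S^2}\nabla h\cdot\nabla\min(h_+,\delta)\le C\delta.$$
Regard $\theta_\delta=\min(h_+/\delta,1)$ as a function of the direction. Then $\int_V|\nabla\theta_\delta|^2\,dx\le C$ uniformly in $\delta$, and $\theta_\delta=0$ on $\Omega'\setminus\overline\Omega$. In \eqref{eq:two} take $\psi=\theta_\delta f_M$, cut off near the center and near infinity. We obtain
$$\int_V\theta_\delta|\nabla f_M|^2\,dx\le CM\Big(\int_{V\cap\{h<\delta\}}|\nabla f|^2\,dx\Big)^{1/2}\longrightarrow0,\qquad\delta\to0.$$
So $\nabla f=0$ in $V$, and by analyticity in $\Omega$. Then $Tf=f/2$, and hence $f=0$.
\end{proof}

\begin{theorem}\label{thm:field}
Suppose that $\Omega$ has two protruding cubic corners with non-parallel axes, and let $0\ne E\in\R^3$. For $-3<\epsilon<-1/3$, the problem \eqref{eq:trans} has no solution $U=E\cdot x+u$ with $u\in\HH$. The spectral measure $\nu_E$ of $\Sg(E\cdot n)$ is absolutely continuous on $(-1/4,1/4)$, and its support contains this interval.
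\end{theorem}
\begin{proof}
Suppose that $U$ is a solution. If $\epsilon=-1$, then Theorem~\ref{thm:local} and Lemma~\ref{lem:halfspace} give $E=0$ at once. Otherwise we apply them to $U+\varsigma U\circ\sigma$, and find that $\sigma_0E=-\varsigma E$ for the linear part $\sigma_0$ of every mirror of the two corners. If $\varsigma=1$, this makes $E$ normal to three different planes. If $\varsigma=-1$, it makes $E$ parallel to both axes. In either case $E=0$, a contradiction.

The problem for $U$ is equivalent to $(T-\lambda)u=\Sg(E\cdot n)$. This equation is solvable whenever $\lambda$ lies outside the support of $\nu_E$. Hence the support contains $(-1/4,1/4)$.

Finally, let $f\in\HH_\varsigma$ and $f'=(\frac12-T)f\in\HH_\varsigma$. Then $\langle f',\psi\rangle=\int_\Omega\nabla f\cdot\nabla\bar\psi\,dx$. Take $\psi$ equal to $1$, and then to $E\cdot x$, near $\overline\Omega$. This shows that $f'$ has total charge zero, and that its dipole moment $d$ satisfies
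$$E\cdot d=\int_\Omega E\cdot\nabla f\,dx=\langle f,\Sg(E\cdot n)\rangle.$$
By Theorem~\ref{thm:far}, $\sigma_0d=-\varsigma d$ for all the mirrors, so $d=0$ as before. Thus $\Sg(E\cdot n)$ is orthogonal to $\HH_1$ and $\HH_{-1}$. Since $0$ is not an eigenvalue, $\nu_E$ has no singular part in $(-1/4,1/4)$.
\end{proof}

\end{document}
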